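\documentclass[11pt]{article}
\usepackage{geometry,amsthm,amsmath,amssymb}
\newcommand{\bb}{\mathbb}
\newcommand{\weak}{\rightsquigarrow}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\MacP}{MacP}
\DeclareMathOperator{\supp}{supp}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{A counterexample to the infinite MacPhersonian conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The infinite MacPhersonian conjecture states that the poset of rank $r$ oriented matroids on a countable ground set has the homotopy type of $BO(r)$, so that matroid bundles are equivalent to vector bundles. We disprove it in rank 4. The extra homology class comes from a rigid uniform oriented matroid in which every new element is a substitute for an old one.
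\end{abstract}

\section{Introduction}

The \emph{MacPhersonian} $\MacP(r,n)$ is the poset of rank $r$ oriented matroids on $[n]$, ordered by weak maps. Adding loops gives inclusions whose union is $\MacP(r,\infty)$. We identify posets with their order complexes. Passing from a subspace to its oriented matroid induces a map $\mu : G(r,\bb R^n) \to \MacP(r,n)$. A conjecture originating with MacPherson \cite{Mac93,MZ93} asserts that the two spaces are homotopy equivalent for all $n \le \infty$.

The conjecture was proved in rank 2 by Babson \cite{Bab93} (see also \cite{Aba22}) and in rank 3 by Dobbins \cite{Dob25}. Anderson and Davis \cite{AD02} showed that $\mu$ is injective on mod 2 homology in every rank. A published proof of the whole conjecture was withdrawn \cite{Bis09}. Liu \cite{Liu16} disproved the more general conjecture on combinatorial Grassmannians, and singled out the MacPhersonian as an important remaining case. We prove the following.

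\begin{thm}\label{main}
For some $i$, the map $\mu_* : H_i(BO(4);\bb Z_2) \to H_i(\MacP(4,\infty);\bb Z_2)$ is not surjective.
\end{thm}

Since $\mu_*$ is injective, the two spaces have different mod 2 Betti numbers. The same is then true of $G(4,\bb R^n)$ and $\MacP(4,n)$ for all large $n$. We do not treat ranks above 4, and we make no attempt to estimate $i$.

\paragraph{Matroid bundles}

The space $\MacP(r,\infty)$ classifies rank $r$ matroid bundles \cite{AD02}, which include the tangent bundles of combinatorial differential manifolds. Thus $n=\infty$ is the case that matters for bundle theory. By Theorem~\ref{main}, some matroid bundle over a finite complex is not isomorphic to one induced by a vector bundle. Also, some nonzero mod 2 characteristic class of matroid bundles vanishes on all vector bundles. The existence of such classes was left open in \cite{AD19}.

\paragraph{Extension spaces and mutations}

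Disconnected extension spaces were found by Mn\"ev and Richter-Gebert \cite{MR93}, and for realizable oriented matroids by Liu \cite{Liu16}. Gu and Knauer \cite{GK26} recently found disconnected mutation graphs. These obstructions depend on the ground set being fixed. On an infinite ground set one can try to evade them by adding new elements in general position and then deleting the old ones. We construct an oriented matroid for which this is impossible.

\vspace{12pt}

The construction has two layers. Almost all of its pseudoplanes are arranged along finitely many thin \emph{tubes}. Inside a tube, a self-supporting system of inequalities forces any new pseudoplane into one of a discrete set of slots. The other pseudoplanes, called \emph{markers}, hold the tubes in place, and are themselves held in place by their slots in other tubes. This circle closes because a tube of fixed cross-section can have arbitrarily many slots.

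The directed cycles inside a tube are those of the non-Euclidean oriented matroids of Edmonds, Fukuda and Mandel \cite[Sec.\ 10.4]{BLSWZ}. The idea of a family of signs which protect one another is taken from \cite{Liu16}. Replacing exact incidences by one-sided perturbations is a device of Mn\"ev and Shor \cite{Sho91}.

Section 2 reduces the theorem to the existence of a suitable sign pattern. Section 3 constructs tubes. Section 4 assembles them.

\section{Oriented matroids}

\subsection{Basic definitions}

We refer to \cite{BLSWZ} for background. We write $[abcd]$ for the chirotope of a rank 4 oriented matroid. There is a weak map $N \weak N'$ if the chirotope of $N'$ arises from that of $N$ by changing some signs to 0. The chirotope axiom says that the determinant identity
\begin{equation}\label{gp}
[axyz]\,[b_1b_2b_3b_4] = \sum_{i=1}^4 [b_ixyz]\,[b_1\cdots b_{i-1}\,a\,b_{i+1}\cdots b_4]
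\end{equation}
is respected by signs: if no term on the right is negative then the left side is not negative, and it is positive if some term is. If two elements are common to all brackets we get the \emph{three-term relation}. It says that the other elements are cyclically ordered along the line where those two meet, each changing sign once.

We think of elements as pseudoplanes in $\bb{RP}^3$. A family of smooth pseudoplanes, any three meeting transversally in one point and no four meeting, defines a uniform oriented matroid. A real \emph{plane} is a linear form, normalized to lie in $S^3$ when we measure distances. The distance from a plane $g$ to a point $O$ is $|g(O)|$.

\subsection{Patterns}

A \emph{pattern} assigns nonzero signs to some quadruples from $[n]$, where $n>4$. The members of $[n]$ are its \emph{roles}. A \emph{copy} of the pattern in $N$ is an assignment of distinct signed elements to the roles under which these signs hold, for one of the two chirotopes of $N$. We identify a copy with its negative.

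\begin{prop}\label{criterion}
Theorem~\ref{main} follows from the existence of a pattern with these properties.
\begin{enumerate}
\item[(S)] If $C$ is a copy in $N$ and $p$ is a nonloop, then for a unique role and sign, replacing the element in that role by $\pm p$ gives a copy. This role and sign do not change when members of $C$ are replaced in this way.
\item[(R)] Let $C$ be a copy in $N$ and $N \weak N'$. Suppose no member of $C$ is a loop of $N'$, and all but at most three members can be partitioned into bases of $N'$. Then $C$ is a copy in $N'$.
\item[(G)] There are uniform oriented matroids on the $2^n$ sets obtained by choosing one element from each pair $\{r,\bar r\}$, $r \in [n]$. They agree on common subsets, and the only copy in any of them is the identity on $[n]$.
\end{enumerate}
\end{prop}

\begin{proof}
We use $\bb Z_2$ coefficients. Fix $m \ge 2n$, and let $P(N) \subset \bb R^m$ be the convex hull of the indicator vectors of the bases of $N$. Let $Y$ be the space of pairs $(q,x)$, where $q$ lies in the open simplex of a chain $N_0 < \dots < N_k$ of $\MacP(4,m)$ and $x \in P(N_0)$. The projection to $\MacP(4,m)$ has convex fibers, so it is a homotopy equivalence over every subcomplex.

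By (S), a copy in the restriction of $N_k$ to $\supp x$ extends to a \emph{coloring} of $\supp x$ by signed roles, in which every transversal is a copy. A coloring extends uniquely to nearby points of $Y$. So the triples $(q,x,\text{coloring})$ form a Hausdorff space $\tilde Y$ with a local homeomorphism to $Y$. Let $w_r$ be the total weight of color $r$ minus $4/n$. This defines $w : \tilde Y \to \bb R^{n-1}$.

We claim that $w^{-1}(0)$ is compact. Let $(q,x)$ be a limit of zeros which all have the same top oriented matroid $N$ and the same coloring. Let $N'$ be the top oriented matroid at $q$. Then $x \in P(N')$ and each color has weight $4/n$. For $l=\lfloor n/4 \rfloor$, the vector $lx$ lies in the independence polytopes of the $l$-fold union of $N'$ and of the partition matroid of the colors. The intersection of two such polytopes has integral vertices \cite{Edm70}. Hence $\supp x$ contains $l$ disjoint bases of $N'$ in which no color is repeated. Complete their union to a transversal in $\supp x$. By (R) it is a copy in $N'$, and by (S) it induces the given coloring. This proves the claim.

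The pullback of the Thom class by $w$ therefore has compact support, and pushes forward to a class $\phi$ of degree $n-1$ on $Y$. Let $B \subset \MacP(4,m)$ consist of the oriented matroids with a coloop. Over $B$ some $x_e$ equals 1, so there are no zeros. There are also none over realizable oriented matroids: the role of an added real plane would be locally constant on $S^3$. Thus $\phi \in H^{n-1}(\MacP(4,m),B)$ and $\mu^*\phi = 0$.

Let $K$ be the set of $x \in [0,1]^{2n}$ with sum 4 whose support contains no pair $\{r,\bar r\}$. It is a union of $2^n$ hypersimplices. Their facets $x_e=0$ cancel in pairs, so $K$ is a cycle relative to the set $K_1$ where some $x_e=1$. By (G), each face of $K$ is $P(N)$ for an oriented matroid $N$ obtained from the given ones by turning elements into loops and coloops. The part of $Y$ over these $N$ projects to $K$ with contractible fibers, and likewise the part over $B$ projects to $K_1$. We obtain a class $z \in H_{n-1}(\MacP(4,m),B)$. By (G) it meets $w^{-1}(0)$ once, transversally, so $\phi(z)=1$. This holds for every $m$, so $z$ does not come from the Grassmannian in the limit either.

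Finally, $B$ is covered by the subcomplexes on which a given element is a coloop. Their intersections are MacPhersonians of rank at most 3. These are homotopy equivalent to the corresponding Grassmannians \cite{Bab93,Dob25}, and $\mu_*$ is injective \cite[Thm.\ B]{AD02}, so $\mu_*$ is an isomorphism for each of them. By Mayer--Vietoris it is an isomorphism over $B$. If $\mu_*$ were onto $H_{n-1}(\MacP(4,\infty))$, the five lemma would put $z$ in its image.
\end{proof}

\subsection{Dense sets of planes}

Fix 20 generic points $O_j$. Let $\Omega_0$ be the set of planes at distance more than $1/S$ from all of them. Let $\Omega \supseteq \Omega_0$ be open and symmetric, and let $X$ be a countable dense subset of $\Omega$ in general position.

\begin{prop}\label{dense}
Let $c>0$, and let $S$ be large in terms of $c$. For each $\eta>0$ there is a finite $U \subset X$ such that the following hold for every $N$ containing $U$ with its real signs, even if one member of $U$ is omitted.
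\begin{enumerate}
\item[(a)] Each nonloop $x$ has a \emph{position} $\hat x \in S^3$, with $\hat u=u$ on $U$, with this property. Suppose $|\det(\hat x_1,\dots,\hat x_4)|>\eta$, and either some $x_i$ is in $U$ or the pencil spanned by two of the positions meets the $\eta$-interior of $\Omega$. Then $[x_1x_2x_3x_4]$ is the sign of the determinant. We call such signs \emph{robust}.
\item[(b)] Suppose $N \weak N'$, where $N'$ has no loops, and each rank 3 flat of $N'$ misses four elements whose positions have determinant at least $c$ in absolute value. Then all robust signs are nonzero in $N'$.
\end{enumerate}
\end{prop}

\begin{proof}
By passing to an ultraproduct of counterexamples, it suffices to treat $U=X$ and $\eta=0$.

(a) Fix $u \in X$. The set $X$ projects densely to the sphere of the contraction $N/u$. A nonloop $x$ of $N/u$ lies in the cone of three signed members $b_1,b_2,b_3$ of $X$. Take $w \in X$ near the midpoint of $b_1b_2$, on the side away from $b_3$. By circuit elimination, $x$ lies in the cone of $w,b_2,b_3$ or of $b_1,w,b_3$. Bisecting longest edges, we enclose $x$ in triangles which shrink to a point. By \eqref{gp}, three elements whose points are independent have the sign of those points.

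The point of $x$ is an oriented line through $u$. The lines for $u$ and $u'$ are coplanar, since both lie in the hyperplane determined by the signs $[uu'wx]$, $w \in X$. Hence all these lines pass through one point $\hat x$. This settles quadruples containing a member of $X$. If the pencil of $\hat x_3$ and $\hat x_4$ meets $\Omega$, use \eqref{gp} to expand $x_4$ in $x_3$ and three members of $X$ surrounding a point of the pencil. Every other bracket then contains a member of $X$.

(b) We show that no rank 3 flat $H$ of $N'$ contains four members of $X$. Then (a) applies to $N'$ and gives the same positions.

Suppose $H$ does, and let $Y$ be its cocircuit. Since $Y$ lies below a covector of $N$, there is a real hyperplane $h$ whose signs agree with the nonzero signs of $Y$ on $X$. Some $z \in X \cap H$ lies off $h$. As $z$ is not a loop, it is not surrounded by four nearby members of $X \setminus H$. So $H$ contains $X \cap V$ for some ball $V$.

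Let $\Gamma$ be the cone spanned by the positions of four elements off $H$, as in the hypothesis, signed by $Y$. If $a,b \in X \cap H$ are generic and the line $ab$ meets the interior of $\Gamma$, then $a$ and $b$ are parallel in $N'$. Otherwise they would span $H$ together with one of three fixed elements, and the real hyperplane spanned by that triple would separate two generators of $\Gamma$. In particular $X \cap V$ lies in one parallel class. Shrink $V$ so that its members are positively parallel.

Let $x \in X$ not be parallel to $V$. Every $w \in X$ for which the line $xw$ meets $V$ lies in the flat spanned by $x$ and $V$. Otherwise we could complete $V,x,w$ to a basis by an element $y$ such that $[bxwy]$ takes both signs for $b \in X \cap V$. So each point of $\Omega$ has a neighborhood inside a proper flat, and each component of $\Omega_0$ lies in one parallel class. Two adjacent components lie in a common rank 3 flat. Since $S$ is large, an open set of lines through its cone $\Gamma$ meets both. So all of $X \cap \Omega_0$ is one parallel class. But two triples which complete this class to a basis and span different real hyperplanes give it incompatible sign patterns.
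\end{proof}

\section{Tubes}

\subsection{Classes, wires and walls}

We use coordinates $(\zeta,z) \in \bb R^2 \times \bb R$. A tube has finitely many \emph{classes} $x$, each with an affine function $u_x(\zeta)$. The \emph{leaf} $x_k$ of \emph{level} $k \in \bb Z$ is the graph
\[
z = \Lambda u_x(\zeta) + k + f_x(\zeta),
\]
where $\Lambda$ is large and $f_x$ is smooth with compact support. A tube also has finitely many vertical planes called \emph{frames}. Two frames meet in a \emph{ruler}. We write $a<b$ at a ruler if $a$ meets it below $b$. The \emph{gap} from $a$ to $b$ is the height of $b$ minus that of $a$. The \emph{real gap} is the same with the functions $f$ left out. We may adjust real gaps by bounded amounts, by changing the constant terms of the $u_x$ by $O(1/\Lambda)$.

A \emph{wire} from $a$ to $b$ with \emph{offset} $\alpha$ is a frame on which the real gap is $\alpha+\sigma t$. Here $t$ is arclength in a chosen direction, called downstream. The constant $\sigma>0$ is so small that $\sigma t$ is negligible in a disc containing all rulers. A \emph{flat} wire has $\sigma=0$. One wire serves all vertical translates of the pair $(a,b)$. As $\Lambda \to \infty$, a wire between classes $x$ and $y$ tends to the line $u_x=u_y$.

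We derive inequalities by transitivity on a ruler and by the following rule, for elements of different classes and a frame $B$ which is not flat for them.
\begin{enumerate}
\item[(M)] If $a \le b$ at a ruler of $B$, then $a<b$ at each ruler of $B$ lying further in the direction in which the real gap increases.
\end{enumerate}
For example, if $a<b$ where their wire crosses $B$, then $a<b$ at each ruler of $B$ where the real gap exceeds the offset. We call this \emph{transport}. Put $\delta=1/10$.

\paragraph{Bases}
A \emph{quadrilateral} is a cyclic list of affine functions $q_1,\dots,q_4$. A function $u$ \emph{sees} it if the lines $u=q_i$ meet consecutively in four distinct points. These are the \emph{corners}, and the segments between them are the \emph{sides}.

A \emph{base} is a directed graph whose vertices are classes very close to the $q_i$, with each edge going from a class near $q_i$ to one near $q_{i+1}$. It consists of many disjoint 4-cycles and of paths of length 40 joining them. There are two paths for each ordered pair of cycles and each $e \in \{-2,\dots,2\}$. The level is constant around a cycle. Along a path it changes monotonically by $e$, by at most 1 per edge. Each edge $s \to s'$ gets a wire with offset $-\delta$, and stands for the \emph{edge inequality} $s<s'$.

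\paragraph{Walls}
We attach a class $x$ to a base which it sees as follows. Choose two cycles. Their leaves of level $k$ are the \emph{lower} and \emph{upper wall} of $x_k$. We allow one of the two walls to be shifted by a level. Choose three paths:
\begin{itemize}
\item from the lower wall of $x_{k+1}$ to the upper wall of $x_k$;
\item from the upper wall of $x_k$ to the lower wall of $x_{k+1}$;
\item from the lower wall of $x_k$ to the upper wall of $x_k$.
\end{itemize}
Join $x$ by a wire to every vertex $s$ of these cycles and paths, directed along its side towards the next side. The offset from $x_k$ to $s$ is $-\delta$ on the upper wall and $\delta$ on the lower wall, hence $1+\delta$ on the lower wall of $x_{k+1}$. It is interpolated linearly along the paths. The \emph{wall inequalities} say that $x_k$ is under its upper wall and over its lower wall, at all rulers on the sides.

Along an edge $s \to s'$ the offset drops by less than $\delta$. So $s<s'$, by transport, at the ruler where the wires $(x,s)$ and $(x,s')$ meet. For any $p$ of class $x$ we obtain
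\begin{equation}\label{step}
p \le s \text{ inside the side of } s \quad\Longrightarrow\quad p<s' \text{ along the side of } s'.
\end{equation}
We say that $p$ is in \emph{slot} $k$ if it satisfies the wall inequalities of $x_k$.

\paragraph{Tests}
Let $x,y$ be attached to one base, seen by every function between $u_x$ and $u_y$. Let $R$ be a ruler within $O(1/\Lambda)$ of a point $\zeta_0$ with $u_x(\zeta_0)=u_y(\zeta_0)$, and let $e \in \{0,\pm1\}$. A \emph{test} deduces $x_k<y_{k+e}$ at $R$ from wall inequalities.

Choose functions $u_x=w_0,w_1,\dots,w_N=u_y$ which agree at $\zeta_0$ and stay close to the segment from $u_x$ to $u_y$. We require that each line $w_i=w_{i+1}$ cross the interior of a side of $w_i$. This is possible because two lines from $\zeta_0$ to a side give two independent directions for the steps. The steps are small, so the crossing point is also inside a side of $w_{i+1}$.

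Make the $w_i$ new classes, with the upper wall of $w_i$ equal to the lower wall of $w_{i+1}$. Consecutive classes share no other cycle or path. If $e \ne 0$, one of them has a shifted wall. Adjust constants so that the $N$ real gaps at $R$ are equal, hence tiny. Join $w_i$ to $w_{i+1}$ by a wire with slightly smaller offset, directed from the side towards $\zeta_0$. This offset exceeds $-2\delta$, so $w_i<s<w_{i+1}$ where the wire crosses the side. Rule (M) and transport carry $w_i<w_{i+1}$ to $R$.

\paragraph{Gates}
A \emph{gate} for $x$ at $R$ is a new class $w$ close to $x$, with the same upper wall and a different lower cycle. The line $u_w=u_x$ passes through $\zeta_0$ and crosses a side. It carries a wire from $x$ to $w$ with offset $-\delta$, directed towards the side. The real gap at $R$ is $-2\delta$, and we add the test $x_k<w_k$ at $R$.

If $p \le w_k$ at $R$, then $p<w_k$ on the wire, and $p<w_k<s$ where it crosses the side. Thus an element $p$ of class $x$ is under the upper wall of $x_k$ if and only if $p<w_k$ at $R$.

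\paragraph{Conflicts}
Two classes are in \emph{conflict} if a wire between them, with offset 0, has three rulers at which we can deduce $x_k<y_k$, $x_k>y_k$, $x_k<y_k$, in this order or with signs reversed. By the three-term relation, slot $k$ cannot then be occupied in both classes.

Three tests produce a conflict. There is also a way which needs no intermediate classes. Let the \emph{twin} $\bar x$ be very close to $x$, with the two walls exchanged and with the second copies of the paths. Let the line $u_x=u_{\bar x}$ cross two sides. It meets each wall twice. Transport gives $x_k<s<\bar x_k$ on one wall and $\bar x_k<s<x_k$ on the other, and three of the four crossings alternate.

\paragraph{End markers}
At the last level $k$ of $x$, take single leaves $m_1,m_2,m_3$ of three new classes close to $x$. They have only an upper wall, namely that of $x_k$. Add a flat wire from $x_k$ to $m_1$ with offset $1/4$, crossing a side. Add flat wires from $m_i$ to $m_{i+1}$, for $i$ mod 3, with offset $\delta/4$, crossing three different sides. The wall offsets of the $m_i$ are $-1/2$, with this exception: on the side chosen for $m_i,m_{i+1}$ they are $-1/2+\delta/4$ and $-1/2-\delta/4$, respectively.

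Then \eqref{step} holds for these classes. By transport, an element of class $x$ which is below $m_1$ on their flat wire is under the last upper wall. In the same way, $m_i<m_{i+1}$ on their wire gives the wall inequalities of $m_i$. We do the same upside down at the first level.

\subsection{The contents of a tube}

Each tube starts from a class 0 with $u_0=0$, and some of the following \emph{prescribed} frames.
\begin{itemize}
\item Two \emph{exact frames} through $\zeta=0$, with a gate for class 0 at their ruler.
\item For each \emph{cable}, two \emph{mate classes} $y,v$ with $u_y=\nu\cdot\zeta-a$ and $u_v=2(\nu\cdot\zeta-b)$. They have three parallel flat wires of offset 0, for the pairs $(0,y)$, $(y,v)$, $(v,0)$. If the tube \emph{sends} the cable, each wire has two tests, which make the gap negative at one ruler and positive at another, in the same direction on all three. If the tube \emph{receives} the cable, each wire has a gate $w$ for each of its two classes, together with tests $q_k<w_k<q_{k+1}$ for the other class $q$.
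\item In a tube called a \emph{bridge}, a received cable has no mate classes. It has just the three parallel frames, each with a gate for class 0.
\end{itemize}

We add \emph{switch classes}. Each sent mate class $y$ forms a triangle of conflicts with new classes $y',y''$. Class 0 has five switches, with triangles of conflicts $\{0,a,a'\}$, $\{a,a',b\}$, $\{b,b',b''\}$. We may also add any number of extra classes. All the classes so far have disjoint cycles.

Choose four tiny generic quadrilaterals $Q_i$, for $i$ mod 4. The convex hull of the classes so far should see $Q_1$, and the convex hull of $Q_i$ should see $Q_{i+1}$. Build a base $B_i$ at $Q_i$. Attach the classes so far to $B_1$. Attach the vertices of $B_i$ to $B_{i+1}$, using disjoint cycles for adjacent vertices.

Give every edge of every base a test on its own wire, so far upstream that all corners lie well downstream. The classes created by this test stay near the hull of $Q_i$, so their corners stay bounded and this is possible. They are attached to $B_{i+1}$ and need no further tests. This is why the construction terminates.

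The classes other than 0, the mate classes and the classes of end markers are called \emph{dense}. Give a twin to each dense class which is not a switch. Then give end markers to all dense classes, including twins, to class 0 and to the sent mate classes. The vertices of the bases have a common interval of levels, and every other class has those levels for which its walls exist.

Finally, add auxiliary frames to form the rulers mentioned above, and to put two rulers on each edge wire between its test and the first corner. For each wall, also add two frames which cross one side, and which cross the line of another side beyond all wires, one at each end. All choices are generic. A triple of frames is \emph{needed} if it contains at most one prescribed frame, or the two exact frames and a frame which is not prescribed. Only needed triples enter the deductions above.

\begin{prop}\label{model}
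For large $\Lambda$ there are functions $f_x$, with $f_0=0$ and with support and derivatives bounded independently of $\Lambda$, such that all wall and edge inequalities hold and any three leaves or frames meet transversally in at most one point. The exceptions are two conflicting leaves of equal level with their wire, and certain triples involving classes of one cable at distinct levels differing by $O(\Lambda)$.
\end{prop}

\begin{proof}
We prescribe the gap along each wire inside the disc. It lies in $(-1,0)$ from a leaf to its lower wall. On a conflict wire it lies in $(-1,1)$, with the required signs. On other wires which are not flat it lies in $(0,1)$. On a sending wire it lies in $(-1/2,1/2)$ and increases once through 0. On the other flat wires it is the real gap. Outside the disc the gap returns to the real gap, crossing integers only upwards and, on flat wires, not at all.

These values come from functions $f_x$ if they are consistent wherever wires forming a cycle of classes are concurrent. By genericity this happens only at corners, at crossings of a side by a wire between two nearby classes, at the points $\zeta_0$, and at the common point of three conflict wires or three wires between end markers. In the first two cases one gap must be the sum of two others and a constant of absolute value less than $1/2$, which is compatible with the prescribed intervals. At $\zeta_0$ we divide the desired gap at $R$ equally along each test, taking it to be $1/2$ for a gate. The last case is immediate. Subtract $f_0$ from all the functions.

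For large $\Lambda$, three leaves with noncollinear gradients meet transversally at most once. So do two leaves and a frame not parallel to their line. For two leaves and their wire the claim follows from the choice of the gap. The three classes of a cable have collinear gradients, but at a common level the three wires are at distinct positions, so no other triple among these six planes meets in the disc.
\end{proof}

\subsection{Deductions in an oriented matroid}

Suppose an oriented matroid contains elements for the frames and for the leaves. We allow leaves of class 0, mate classes, switches and twins to be absent. Suppose also that some further elements have been assigned classes. We say that the \emph{coarse signs} hold if these three conditions do: the elements with classes are linearly ordered on each ruler; on their traces in each frame, the rulers of needed triples come in the order of the model; and (M) is valid. Section~\ref{sec:sat} will deduce all this from the three-term relation.

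\begin{prop}\label{logic}
Assume the coarse signs and the wall and edge inequalities, the latter from their tests downstream.
\begin{enumerate}
\item[(a)] An element of class $x$ is in at most one slot. It is in one if it is over the first lower wall and under the last upper wall.
\item[(b)] The conclusions of tests, gates and conflicts hold for any elements in the relevant slots. Two elements of class 0 in different slots are ordered by level at the ruler of any gate for class 0.
\item[(c)] Replace a leaf by an element in its slot, or a frame by any element, so that the coarse signs still hold. Then all the inequalities still hold, and other elements keep their slots.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By \eqref{step}, an element is strictly under a wall inside all its sides or strictly over it inside all of them. By the three paths, being over the upper wall of $x_k$ is equivalent to being over the lower wall of $x_{k+1}$, and implies being over the lower wall of $x_k$.

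(b) The deductions used only wall inequalities, edge inequalities and coarse signs. If $p$ and $q$ are in slots $k<l$, then $p<w_k<q$ at the gate.

(c) An edge inequality persists, by (M) from a ruler upstream, unless an endpoint or the wire of that edge was replaced. So only edges of one base $B_i$ are in doubt. For classes attached to the other bases, \eqref{step} is valid. Each wall has a side and a ruler not involving the replaced element, unless that element is the leaf whose wall it is. Hence their wall inequalities hold. The tests now give the edge inequalities of $B_i$, and \eqref{step} gives the remaining wall inequalities. The same argument preserves slots.
\end{proof}

\section{Main proof}

\subsection{The axes}

Index the points $O_j$ by $\bb Z_{20}$. Call two indices \emph{distant} if they differ by at least 3. Fix a generic plane $e_j$ through $O_j$ and $O_{j+1}$, and affine coordinates $(\xi,z)$ on its complement in which $O_j$ is the vertical direction. \emph{Star $j$} will be a finite set of vertical lines, called \emph{axes}, each carrying a tube.

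We use constants
\[
S,\quad T,\quad \Lambda,\quad 1/d,\quad Z,\quad Z',\quad 1/\eta_0,\quad 1/\eta,\quad 1/\eps,
\]
each large in terms of those before it. The axes and the contents of the tubes are chosen first, for $d=0$. They are stable under the perturbation caused by $d>0$. Free parameters are algebraically independent.

A tube is placed on the axis $\xi=\xi_0$ by putting $\zeta = Z(\xi-\xi_0)/(\eps\Lambda)$ and multiplying heights by $\eps$. Its levels fill the \emph{segment} $|z| \le T$. Its frames pass within $O(\eps)$ of the axis. Its dense leaves are steep, and as $Z \to \infty$ each dense class tends to a plane containing the axis. A plane of bounded slope crossing the segment is nearly horizontal in the tube's coordinates, so it will have class 0. The point where a plane meets an axis is its \emph{reading} there.

Star $k$ has the following axes.
\begin{enumerate}
\item Five generic \emph{plain axes} and two generic \emph{hubs}.
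\item For each pair of \emph{reference planes}, their common line and one more line in each. There is one generic pair through $O_k$. For $a=k-1$, and for each $a$ distant from $k-1$, there is also a pair $F^\pm_{a,k}$ through $O_k$ passing within $O(d)$ of $O_a$. In the coordinates of star $a$, the pair $F^\pm_{a,a+1}$ is given by $z=(\nu\cdot\xi\pm c)/d$, where $c>|\nu\cdot\xi_0|$ for all axes of that star. Its common line $H_a$ lies in $e_a$ and passes within $O(d)$ of $O_a$.
\item The axes of some \emph{kits}. A kit for a reference plane $E$ consists of skew lines $R_1 \ni O_{k'}$ and $R_2 \ni O_{k''}$, where $k,k',k''$ are pairwise distant and, for $E=F^\pm_{a,k}$, different from $a$. Let $E_i$ be the plane spanned by $O_k$ and $R_i$. The lines $E \cap E_1$, $E \cap E_2$, $E_1 \cap E_2$ are axes of star $k$. The line $R_i$ is an axis of its own star, with a \emph{short} segment missing all other axes.
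\item For each $b$ distant from $k$, a \emph{bridge}: a line through $O_k$ meeting the second hub of star $b$ at distance $d$ from $O_b$. In a bridge we use $Z'$ in place of $Z$.
\end{enumerate}
The segments are disjoint. The exact frames of an axis other than a bridge are the reference planes and planes $E_i$ containing it, completed to a pair by generic planes. We choose the exact frames of the plain axes before the kits. Together with the $F^\pm_{a,a+1}$, they are the \emph{calibration frames}.

For $v \in E$, let $\ell(v)$ be the line through $v$ meeting $R_1$ and $R_2$. A kit \emph{serves} $v$ if $\ell(v)$ meets both short segments. Each $F^\pm_{a,k}$ has one kit, serving the points near $O_a$.

Choose $c_0>0$ so that any plane is within $c_0$ of at most three of the $O_j$, and so that the calibration frames of star $j$ are further than $c_0$ from $O_{j+1}$. A generic reference plane has finitely many kits, with the following property. Take any three lines in it through a point $v$, at distance at least a fixed multiple of $c_0$ from $O_k$. Then some kit serves $v$, and the three planes spanned by $\ell(v)$ and these lines miss every $O_j$. Such kits exist locally by choosing $\ell(v)$ generically, and finitely many suffice by compactness. For large $S$ the three planes lie in $\Omega_0$.

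Within a star, every axis other than the hubs, the bridges and the short tubes sends a cable to the first hub. The first hub sends one to the second. The second sends one to every remaining axis of the star, and to each bridge that meets it.

We add extra classes until the plain tubes carry almost all dense classes, in equal shares. There is then a $c>0$ such that any fifth of the leaves contains four whose determinant is at least $2c$ in absolute value, and $S$ is chosen for this $c$.

\subsection{Deriving signs from orders}

The \emph{order} of two planes on an axis is their sign together with its two exact frames. A \emph{side sign} is the sign of a plane together with three exact frames through one point. The side signs used below will always be robust.

\begin{prop}\label{derive}
Let $E,E'$ be a pair of reference planes.
\begin{enumerate}
\item[(a)] For generic planes $a,b,c$ and a kit serving $v=a \cap c \cap E$, there are three \emph{partners} $a',b',c'$ such that orders and side signs force $[abcE]$ in every oriented matroid.
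\item[(b)] For generic planes $g_1,\dots,g_4$ there are two planes $h,h'$, as close to $g_1$ as we like, such that signs containing $E$ or $E'$ force $[g_1g_2g_3g_4]$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $D,D'$ be the other exact frames of the two axes in $E$. Regard the trace of a plane in $E$ as the point of $\bb R^2$ given by its two readings. Then \eqref{gp} gives
\begin{equation}\label{slide}
[abcE][a'DD'E] = [a'bcE][aDD'E]+[DbcE][a'aD'E]+[D'bcE][a'DaE].
\end{equation}
So if $a-a'$ lies in the quadrant which increases the area of the triangle $abc$, orders force $[abcE]$ from $[a'bcE]$. Taking $a'=b$ shows that orders alone force the sign of a triangle whose middle vertex in one coordinate is extreme in the other.

Move $b$ along a coordinate direction to a point $b_0$ on the line $ac$. The traces $a,b_0,c$ pass through $v$. The partners are small perturbations of the planes spanned by these traces and $\ell(v)$. Choose the trace $b'$ near $b_0$, and the traces $a',c'$ much nearer to $a,c$, so that three uses of \eqref{slide} give $[abcE]$ from $[a'b'c'E]$.

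We can still tilt each partner about its trace. Tilt $a'$ and $c'$ so that their common line meets $R_1$ and $R_2$. The value of $b'$ where this line meets $E$ is a linear combination of its values at those two points. Tilt $b'$ so that both terms have the same sign. Finally move the line $a' \cap c'$ very slightly off each $R_i$, so that the partner in the middle on $E \cap E_i$ is extreme on $R_i$. Orders now force $[a'b'c'E_1]$ and $[a'b'c'E_2]$. The three-term relation on $a' \cap c'$ gives $[a'b'c'E]$. Its other brackets are orders on the three lines $E \cap E_1$, $E \cap E_2$, $E_1 \cap E_2$.

(b) Take $h$ near $g_1+\rho g_4$ and $h'$ near $h+\rho' g_3$, with $\rho$ small. Expand $g_4$ in the basis $h,g_1,E,E'$. Choose the two tiny coefficients of $E,E'$ so that their terms in \eqref{gp} have the sign of the total. This reduces $[g_1g_2g_3g_4]$ to $[g_1g_2g_3h]$. In the same way reduce that to $[g_1g_2g_3h']$. Now expand $h'$ in $g_1,g_2,E,E'$. Only the terms of $E$ and $E'$ contribute. Their sum does not depend on $\rho'$, so we can choose $\rho'=O(\rho)$ to give them the same sign.
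\end{proof}

This also works when the given sign is of order $\eps$. The perturbations are then taken of order $\eps$.

\subsection{Markers and mates}

The \emph{special markers} are the frames, the end markers, and the planes created in the following three steps. In them, the \emph{host} of a tube of star $j$ is star $k=j+1$, and we use the reference planes $F^\pm=F^\pm_{j,k}$. The one exception is that a triple containing a frame of a cable sent from star $b$ uses $k=b+1$.
\begin{enumerate}
\item For each needed triple $A,B,C$, choose new generic planes $G^\pm$ near $O_j$, crossing the axis beyond the two ends at heights of order $\pm 1/d$. Derive $[G^\pm ABC]$ by Proposition~\ref{derive}, with $g_1=G^\pm$.
\item For each flat wire $A$ between end markers $m,m'$, derive $[mm'AF^\pm]$.
\item For each end of a dense class $x$, let $A$ be the flat wire to $m_1$. Choose two \emph{caps} $g^\pm$. The trace of $g^\pm$ in $F^\pm$ is nearly that of a virtual leaf $1/8$ of a level beyond the end, and $g^\pm$ is otherwise generic. Derive $[g^\pm m_1AF^\pm]$.
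\end{enumerate}

All leaves of $x$ have the same reading on $H_j$, because $H_j \subset e_j$. Tilt each cap slightly so that its reading there differs from this one. We choose the side so that \eqref{slide} carries the sign $[g^\pm m_1AF^\pm]$ from the cap to any plane lying on the same sides of it as the leaves do, on both axes of $F^\pm$. On the second axis the leaves are automatically on the correct side, since the cap is beyond the end.

A special marker is \emph{tied} in the stars whose orders are used for it. These stars are pairwise distant. A frame of a cable is tied in only one star. Markers with the same limit as $\eps \to 0$ and $Z \to \infty$ are tied in the same stars.

As $\Lambda$, $1/d$, $Z$ and $1/\eps$ tend to infinity, the special markers and the classes tend to finitely many planes, each passing through some $O_j$. Fix a small $\delta_0$ before choosing $S$. Let $\Omega$ consist of $\Omega_0$ and, for each $j$, the planes which
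\begin{itemize}
\item are at distance more than $\delta_0$ from these limits, from the pencils of all axes and from the other points $O_i$, and
\item are so close to $O_j$ that they miss all segments of star $j$.
\end{itemize}
Take $U$ from Proposition~\ref{dense}. We also require its readings to be $\eta$-dense among those of the relevant part of $\Omega$.

Derive the sign of every quadruple in $U$, using the generic reference planes of a star from whose center all four planes are at least $c_0$ away. Likewise, in star $j+1$, derive the signs of each calibration frame of star $j$ with all triples from $U$ that are $c_0$ away from $O_{j+1}$, taking $g_1 \in U$. The members of $U$ and the planes created here are the \emph{ordinary markers}. They lie in $\Omega$. Each is tied in every star from whose center it has distance more than $1/S$.

A marker is tied \emph{at a tube} if it crosses the segment and is tied in the tube's star. For a bridge it must be tied in both stars which the bridge joins.

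Consider a cable. Its two axes span a plane $P$. Let $\varphi$ be a linear form vanishing at the centers of both stars, equal to 1 along the sending axis in its coordinates. Let $\psi$ be a form vanishing on the sending axis but not on $P$. Put $\eps'=\eps\Lambda/Z$, and let $\gamma$ be a tiny positive constant. The frames of the cable are
\[
P_1=P-\eps'a\varphi,\qquad P_3=P-\eps'b\varphi,\qquad P_2=2P_3-P_1-3\gamma\eps'\psi .
\]
We choose $\varphi$, and in a bridge rescale $\eps$ by a constant, so that they take their prescribed places in both tubes. Each marker $g$ tied at both tubes, written as a graph in the sender's coordinates, gets two \emph{mates}
\[
g^y=g+t(P_1+\gamma\eps'\psi),\qquad g^v=g+2t(P_3-\gamma\eps'\psi/2).
\]
Here $t$ is generic, depends on $g$, and has $t/Z$ very close to 1. The mates are leaves of the mate classes at the level of $g$. In a bridge they have class 0, since $Z' \gg Z$. We have
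\begin{equation}\label{cyclic}
(g^y-g)|_{P_1}=t\gamma\eps'\psi,\qquad (g^v-g^y)|_{P_2}=t\gamma\eps'\psi,\qquad (g-g^v)|_{P_3}=t\gamma\eps'\psi .
\end{equation}
So these three differences vanish at the sender and have a common sign at the receiver.

A plane is \emph{foreign} to a tube if it is not one of its frames, dense leaves, end markers or leaves of mate classes. A foreign plane crossing the segment is a \emph{guest}, unless it is a marker tied there or, in a bridge, a mate in a cable it receives.

\subsection{The arrangement}

\begin{prop}\label{exists}
The markers, mates and dense leaves can be deformed to pseudoplanes with these properties.
\begin{enumerate}
\item[(a)] Near each segment they agree with Proposition~\ref{model}, and each foreign plane crossing it is arbitrarily close to a leaf of class 0.
\item[(b)] Each marker tied there is alone at its level, apart from its mates in a bridge. The tied markers keep their order, and each cap stays on its side of its class.
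\item[(c)] Every subfamily without two conflicting leaves of equal level defines a uniform oriented matroid.
\end{enumerate}
\end{prop}

\begin{proof}
Write each plane as $L+\eps g$, where $L$ is its \emph{limit} as $\eps \to 0$. For a dense class, $L$ runs over an arc of a pencil. We first alter only the functions $g$. Three planes with independent limits still meet once. If three limits satisfy $\sum c_eL_e=0$, the planes meet once provided $\sum c_eg_e$ has a single simple zero on their common line. This holds for real planes. It survives multiplying the $g_e$ by a common positive function along the line, and moving the planes by a common vector field.

By genericity, the dependent triples are the following.
\begin{enumerate}
\item[(i)] Frames of one tube.
\item[(ii)] Triples along the lines used in the derivations for special markers.
\item[(iii)] Markers, mates and frames along the \emph{cable line} $g \cap P$.
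\item[(iv)] Two frames of one cable, or two leaves of one class, with any third plane.
\item[(v)] Dense leaves along a flat wire to an end marker, or along the trace of a cap.
\item[(vi)] Triples along finitely many lines common to a marker or mate and two leaves of different tubes.
\end{enumerate}
The lines in (vi) will miss the sets on which their planes are altered. Mates are always defined by the formulas above from the altered marker and frames, so \eqref{cyclic} is preserved up to a positive factor.

\emph{Step 1: separating markers.} A \emph{cluster} is the set of foreign planes whose limits pass through one point of a segment. If it contains a special marker tied there, multiply the functions $g$ of its markers by a function which rises monotonically to a very large value at that point. For a cap we measure $g$ from the end leaf of its class. In (v), the resulting term increases towards the point and has the favorable sign there, so there is still just one zero.

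The exact frames of the tube have $g=0$, so they are consistent with this scaling. Apart from (i) and the tube's own cables, a dependent line contains another frame of the tube and meets its segment in only three situations:
\begin{itemize}
\item it is a cable line of that frame in a star where the frame is tied;
\item it belongs to a derivation for a frame of a cable into a bridge;
\item it is the second hub meeting a bridge.
\end{itemize}
In the first, the cluster consists of mates and of frames of cables sent from the host, and those frames are tied one star further on. In the other two, it consists of planes tied in hosts or in the stars of their kits. By the distance conditions, none of these planes is tied at the tube in question. So these clusters are not scaled.

\emph{Step 2: narrowing cables.} Suppose the frames of a cable in the plane $P'$ are tied in the star sending a cable in the plane $P$. Their cable lines all equal $P \cap P'$. A triple on this line involving two of them, or their mates, has a function which is the sum of a difference between frames of $P'$ and a term coming from the frames of $P$. By Step 1 the former dominates near the two tubes of $P$.

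Make it dominate along the whole line, by multiplying the functions $g$ for the frames of $P$ by a tiny positive factor near the rest of the line. Where a line of type (ii) in $P$ is crossed, scale all its planes together. The star sending $P$ follows the one sending $P'$, and at most three such planes meet at a point in question. So these requirements contain no cycle and can all be met.

\emph{Step 3: levels.} Fix an integer $K$ much larger than $\Lambda$ times the radius of the supports of the $f_x$. The factor in Step 1 is much larger than $K$. Near each segment, move the foreign planes vertically by $O(K)$ levels, so that they sit at levels divisible by $K$ and (b) holds.

An unscaled cluster is moved as a whole. Its spread is $O(\eps/Z)$, so it fits at one level. The leaves of a dense class are bunched in consecutive groups, strictly preserving their order. At $H_j$, where they all meet, they are moved as a whole together with their cluster. Thus the triples in (iv) still meet once. The tube's frames are vertical, so these motions do not affect dependent triples containing them.

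\emph{Step 4: the tubes.} Now insert the functions $f_x$. This changes only a tube's own leaves, inside a cylinder of radius $O(\eps)$. Proposition~\ref{model} handles triples with at most one foreign plane. Its last exception does not occur, because the occupied levels of class 0 and of the mate classes are $K$ apart.

Foreign planes at different levels do not meet inside the cylinder. Two foreign planes at one level may meet there, in a nearly horizontal line. Such a line crosses a leaf once if it is transversal to the horizontal lines of that leaf, and $\Lambda$ is large. This covers lines parallel to a prescribed frame, since the leaves of mate classes at other levels are too far away. It covers the axis of a dense class at $H_j$, which lies in the generic plane $e_j$. It also covers the line between the mates of two different frames, whose direction is generic. The remaining lines are cable lines of a frame $A$. By Step 2 they lie as close as we like to the trace on $A$ of a leaf of class 0, so Proposition~\ref{model} applies.

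Finally, perturb each dense class near its common line into a real arrangement in general position, and perturb so that no four pseudoplanes meet.
\end{proof}

\subsection{The pattern}

We choose the roles and, for each role, a \emph{ghost}, which is a leaf of the same level in a conflicting class.
\begin{itemize}
\item Every marker is a role. Its ghost is the leaf of the switch $a$ in one plain tube at which it is tied.
\item Every mate is a role. If its class at the sender is $y$, its ghost is in $y'$. At the levels without a mate, the leaf of $y'$ is a role with ghost in $y''$.
\item At a level occupied by guests, the leaf of $b$ is a role with ghost in $b'$. At every other level, the leaf of $b'$ is a role with ghost in $b''$. At a level with no foreign plane, the leaf of $a$ is also a role, with ghost in $a'$.
\item Every leaf of a dense class which has a twin is a role. Its ghost is in the twin.
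\end{itemize}
No two roles conflict, no two ghosts conflict, and each ghost conflicts only with its own role. Moreover, every slot of a dense class, a sent mate class or class 0 either contains a role or conflicts with one. The only exceptions are the slots of class 0 occupied by guests. Let $M$ be the oriented matroid of the roles.

Each role has a \emph{box} of permitted positions. For a marker it is its limit as $\eps \to 0$. Let $x$ be a dense class of star $j$, or a mate class sent from star $j$. Its box is the set of planes whose readings on the plain axes of star $j+1$ and on $H_j$ lie in the intervals spanned by the readings of its leaves. For a mate class, we use both classes of the cable on the plain axes.

Write a plane in the box as $\ell+w/Z$, where $\ell$ is the limit of the class. The plain axes bound $w$ by $O(T)$, and by $O(S)$ for mates. The reading on $H_j$ fixes $w(O_j)$ up to a relative error $O(dT)$. So the gradient of the plane in the tube is as close as we like to that of $x$. For mates, the plane also crosses the axis at height less than $T/4$.

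\begin{defn}
The pattern $\Pi$ consists of the following signs of $M$.
\begin{enumerate}
\item[(C1)] The signs derived for $U$ and for the calibration frames.
\item[(C2)] For each role, its signs at those vertices of $U$ which are at distance more than $\eta_0$ from all planes in its box.
\item[(C3)] The signs $[G^\pm ABC]$ for needed triples.
\item[(C4)] The edge inequalities, and the wall inequalities of dense leaves, end markers, tied markers, and mates at both ends of their cables.
\end{enumerate}
\end{defn}

\subsection{Proof of (S)}\label{sec:sat}

Fix a copy of $\Pi$. By (C1), all nonloops have positions. By (C2), the roles have positions within $O(\eta_0)$ of their boxes. The calibration frames have positions within $O(\eta)$ of theirs.

We say that an element has class $x$ in a tube if its position has nearly the gradient of $x$ and crosses the axis at height $O(T)$. The coarse signs then hold, by the three-term relation. Indeed, such an element crosses each ruler robustly between $G^+$ and $G^-$. This gives the linear order on the ruler, and converts (C3) into the order of rulers on its traces. Rule (M) follows by comparing two rulers with a member of $U$ crossing the trace far downstream, where the sign is robust.

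Each robust sign used here and below contains a member of $U$, or two planes meeting in a generic line near some $O_j$, or a marker and a reference plane. So Proposition~\ref{dense} applies to it.

By Proposition~\ref{logic}(b), the tied markers have their correct orders on all axes. Hence all the derived signs hold. They also hold with a marker replaced by any element which has its slots and nearly its position.

Now let $p$ be a nonloop. We call it \emph{far} from star $j$ if $\hat p$ is at distance at least $1/(2S)$ from $O_j$.

\emph{Step 1: slots of class 0.} If $p$ is far from star $j$, it has class 0 in the tubes of that star. Except possibly in the short tubes, its height is less than $T/4$. The signs $[p\,m_1AF^\pm]$ for the end markers of class 0 are then robust. The tube lies between $F^+$ and $F^-$ on the line $m_1 \cap A$, so $p$ is between the first and last walls. Thus $p$ is in a slot, and by the conflicts this slot belongs to a tied marker or to guests.

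At the plain axes and at the axes in $F^\pm_{j-1,j}$, gates compare $p$ with the members of $U$. So the reading of $\hat p$ is within $O(\eta)$ of the reading of the slot. This can fail only if the slot is near an extreme reading of the tied markers. The extremes for different plain axes are attained by different planes, so for a given marker it fails on at most one of the five. It never fails for guests.

\emph{Step 2: cables.} Suppose $p$ is, at the sender of a cable, in the slot of one of $g,g^y,g^v$. The tests show that $p$ crosses each of the other two between two rulers of the sender. The three-term relation then determines its signs relative to them at the receiver, and they are those of \eqref{cyclic}. So $p$ is below one of the two and above the other. The gates put $p$ in the same slot at the receiver as the plane it stands for.

For mates in a bridge we must first know that they have class 0. The cyclic signs force their positions to vanish at the points where $g$ meets the two axes. So their traces in $P$ are that of $g$, which is enough.

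In particular, suppose $p$ is far from star $j$ and is in the slot of a marker $g$ at a tube which sends to the first hub. Then it is in the slot of $g$ at every tube of the star where $g$ is tied. By Step 1, $\hat p$ is within $O(\eta)$ of $g$. It is then also in the slot of $g$ at the bridges meeting this star.

\emph{Step 3: guests.} Suppose $p$ is far from star $j$ and is in guest slots at four plain axes $L_1,\dots,L_4$. Let $\ell_i$ be the limit, as $Z \to \infty$, of a guest in the slot at $L_i$. Every special marker, mate or leaf which depends on a plain axis of star $j$ passes near $O_j$ and misses these segments. So the $\ell_i$ are independent of the $L_i$. A plane $q$ missing $O_j$ and meeting each $L_i$ in a point of $\ell_i$ is determined by three of these points. Since the fourth axis is generic, $q$ equals the fourth $\ell_i$. By compactness, $\hat p$ is therefore close to the limit $\ell$ of a special marker or a class.

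Choose a star $k$ in which the markers with limit $\ell$ are tied. If $\ell$ is the limit of a dense class of star $i$, or of mates sent from star $i$, take $k=i+1$. For the plane of a cable these choices agree. At the plain axes of star $k$ and at the axes in $F^\pm_{k-1,k}$, the only guests with readings near that of $\ell$ are leaves with limit $\ell$. So either $p$ is in the slot of a marker, or $\hat p$ is within $O(\eta)$ of the box of a class $x$.

In the second case $p$ has class $x$, and it is between the first and last walls. For mates this follows from robust signs, as in Step 1. For a dense class, the gates put $p$ on the correct sides of the caps on both axes of $F^\pm$. By \eqref{slide}, $p$ is on the correct side of $m_1$ where $m_1 \cap A$ meets $F^+$ and $F^-$, hence inside the tube. So $p$ is in a slot of $x$, and by the conflicts this slot contains a role.

\emph{Step 4: different stars.} Suppose $p$ is in the slots of $g$ in one star, and $g$ is also tied in a distant star. Then $p$ is far from the second star. It is not in guest slots at four of its plain axes. Otherwise $g$ would be special by Step 3, and there would be a guest with the same limit. But markers with that limit are tied there, and leaves have the limit of a marker only if it is a frame of a cable, which is tied in one star.

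So $p$ is in the slots of a marker $g'$ near $g$, and $g'$ is tied in the same stars. By Step 2, $p$ is in the slots of both $g$ and $g'$ at a bridge. Hence $g=g'$. Since the stars in which $g$ is tied are connected by bridges, $p$ is in all the slots of $g$.

\emph{Step 5: replacement.} Every $p$ is far from some star. We have therefore found a role $r$ such that $p$ is in all the slots of $r$ and $\hat p$ is within $O(\eta)$ of its box. Applied to the members of the copy themselves, the same argument shows that their positions are within $O(\eta)$ of their boxes.

Replace $r$ by $p$. The signs (C1) and (C3) involving $p$ follow from their derivations. Positions change by $O(\eta)$, which is much less than $\eta_0$, so (C2) holds. If $r$ is an end marker, the derived signs $[p\,m'AF^\pm]$ give its wall inequalities. The coarse signs hold, so (C4) follows from Proposition~\ref{logic}(c). Thus we have a copy.

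Two roles have well separated boxes or occupy different slots of one class in a common tube. So $r$ is unique, and the sign is determined by $\hat p$. Replacements preserve slots and nearly preserve positions, so they preserve the role of $p$. This proves (S).

\subsection{Proof of (R)}

Restrict $N$ and $N'$ to the copy. Each rank 3 flat of $N'$ misses at least $(n-3)/4$ elements. For small $\eps$ almost all elements are dense leaves. So Proposition~\ref{dense}(b) applies, and all robust signs are nonzero in $N'$. This gives (C2).

Every inequality deduced in a tube holds weakly in $N'$. Suppose one is an equality at the conclusion of a use of (M) or transitivity. The three-term relation behind that step has robust coefficients. So the premises are equalities too, and in the case of (M) the two rulers meet the trace in the same point. Following a test backwards, we see that an equality in (C4), or in the conclusion of a test, produces an equality inside a side of some wall.

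Follow \eqref{step} backwards around that wall. Each side collapses to a point. The wall leaf crosses the rulers strictly between $G^+$ and $G^-$, where the signs (C3) are weakly equal. So any three consecutive frames of the wall are dependent in $N'$, and all four contain one line $R$. A frame crossing a side then contains $R$. This applies to the two auxiliary frames added for this wall, so the rulers at which they cross the line of the other side equal $R$. Every wire crosses that line between them. Hence every wire contains $R$.

All wall and edge inequalities now hold weakly on the single ruler $R$. Take $u,u' \in U$ tied at the tube, with $u'$ robustly above $u$. The base has a directed walk from the upper wall of $u'$ down to the lower wall of $u$. It gives $u' \le u$ on $R$, a contradiction.

Thus (C4) and the conclusions of all tests are strict in $N'$. Two tied markers are separated on each axis by a gate leaf, so their order is strict. The derivations now give (C1) and (C3). This proves (R).

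\subsection{Proof of (G)}

Proposition~\ref{exists} gives the $2^n$ oriented matroids, and $M$ is a copy. We show that there is no other copy if $Z$, $U$ and $\eps$ are chosen as stated. Otherwise take a sequence of counterexamples with $Z \to \infty$, $U \to X$ and $\eps \to 0$, and pass to an ultraproduct.

Each element $e$ has a true limit plane $t(e)$, and a position $c(e)$ given by the copy. The real configuration $t$ is a weak image of the oriented matroid. It has no loops, and each of its proper flats misses more than a fifth of the elements. By Proposition~\ref{dense}(b), $t$ has all the robust signs of $c$. A map on a dense subset of an open set which preserves all orientations is projective there, and the signs at its vertices determine every other element. So $t=\theta c$ for a projective transformation $\theta$.

Every dense class consisting entirely of roles has a positive share of the elements. So $\theta$ takes its limit plane to the limit plane of a dense class. Five such planes and their images determine $\theta$. The angles of the classes about their axes are algebraically independent, so $\theta$ fixes all but boundedly many of these planes. Hence $\theta$ is the identity.

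It follows that each class limit has as many elements near it as in $M$, and so does the set of all remaining planes. Replacing a role by its ghost moves an element along an arrow
\[
\text{marker} \to a \to a',\qquad b \to b' \to b'',\qquad \text{mate} \to y' \to y'',\qquad x \to \bar x .
\]
These arrows contain no cycle. So no role has been replaced, and the copy is a permutation of $M$.

The permutation fixes every frame that is not prescribed, since its limit plane is isolated. It preserves each dense class, and the order of its leaves on a ruler, so it fixes the leaves of the bases. Each remaining element is the only one in one of its slots, or is determined by its limit plane, and so is fixed. This proves (G).

By Proposition~\ref{criterion}, the proof of Theorem~\ref{main} is complete.

\end{document}
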